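# Lower Bounds for All Tests between $k$-Consistency and Sum-of-Squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** Local consistency, Sherali–Adams, polynomial calculus and sum-of-squares are hierarchies of tests for the constraint satisfaction problem (CSP). Level $k$ of each works with a table or matrix of size $n^{O(k)}$. We show that for every finite template without bounded width, deterministic time $n^{\Omega(k)}$ is needed even to tell instances rejected by $k$-consistency from instances accepted by level $n^{\Omega(1)}$ of sum-of-squares. No complexity assumption is used. On all other templates the hierarchies collapse, so this is a dichotomy.

We also show that it is EXPTIME-hard to tell rejection at level $n^{\varepsilon}$ from acceptance at level $n^{1-\varepsilon}$. Hence resolution width and the refutation degrees of the three algebraic hierarchies are EXPTIME-hard to approximate within $n^{1-\varepsilon}$. Both theorems carry over to finite-variable logics and the Weisfeiler–Leman algorithm.

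## 1. Introduction

Fix a finite relational structure $\mathbf B$ of finite signature, called the *template*. The problem CSP($\mathbf B$) asks whether a given structure $\mathbf A$ has a homomorphism to $\mathbf B$. We write $n$ for the size of $\mathbf A$, that is, its number of elements and tuples. Four standard hierarchies of tests are used to refute the existence of a homomorphism:

- the $k$-consistency test, which corresponds to the existential $k$-pebble game;
- the Sherali–Adams hierarchy of linear programs;
- the polynomial calculus, a degree-bounded Gröbner basis computation;
- the sum-of-squares (Lasserre) hierarchy of semidefinite programs.

They are defined in Section 1.3. At each level $k$, consistency is the weakest test and sum-of-squares is the strongest.

All four tests build an object of size $n^{O(k)}$, but their output is a single bit. Can this bit be computed faster by other means? Berkholz [Ber13] showed that for $k$-consistency, with $\mathbf B$ part of the input, the exponent has to grow linearly in $k$. Our main result gives this answer for all four hierarchies and everything between them, on every template where it can possibly hold. A template has *bounded width* if some fixed level of the consistency test decides its CSP.

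**Theorem 1.** *Let $\mathbf B$ be a template without bounded width. There is a $\delta>0$ such that, for every sufficiently large fixed $k$, no deterministic multi-tape Turing machine with running time $O(n^{\delta k})$ does the following on all sufficiently large inputs $\mathbf A$:*

- *it rejects if the $k$-consistency test rejects $\mathbf A$;*
- *it accepts if level $\lfloor n^{\delta}\rfloor$ of sum-of-squares accepts $\mathbf A$.*

If the level may grow with the input, the gap becomes almost as large as possible.

**Theorem 2.** *Let $\mathbf B$ be a template without bounded width and let $0<\varepsilon<1/2$. It is EXPTIME-hard, under polynomial-time many-one reductions, to distinguish inputs rejected by the $\lfloor n^{\varepsilon}\rfloor$-consistency test from inputs accepted by level $\lfloor n^{1-\varepsilon}\rfloor$ of sum-of-squares.*

Level $n$ decides CSP($\mathbf B$). Thus $n^{1-\varepsilon}$ cannot be replaced by $n$ unless NP = EXPTIME.

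**Corollary 3.** *Fix a template $\mathbf B$ and one of the four hierarchies.*

1. *If $\mathbf B$ has bounded width, then a single polynomial-time algorithm computes the outcome of all sufficiently high levels.*
2. *Otherwise, computing the outcome of level $k$ requires time $n^{\Omega(k)}$. Moreover, for every $\varepsilon>0$ it is EXPTIME-hard to approximate the least rejecting level within a factor $n^{1-\varepsilon}$.*

The second case includes 3-SAT and 3-colourability. It also includes linear equations modulo a prime, where the tests are therefore provably harder to evaluate than the problem they relax.

We prove both theorems by one reduction. It starts from Horn programs that run on several threads in parallel and produces systems of linear equations. Narrow derivations in these systems can simulate the program. Much wider derivations still cannot reach the goal unless the program does.

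### 1.1. Related Work

Kolaitis and Panttaja [KP03] proved that the existential pebble game is EXPTIME-complete. Berkholz obtained $n^{\Omega(k)}$ lower bounds for this game [Ber13] and for resolution width [Ber12]. The latter paper also proves EXPTIME-completeness, and it settles the consistency test for the 3-SAT template. Two recent preprints [OAI26a, OAI26b] prove an $n^{\Omega(k)}$ bound and EXPTIME-completeness for Weisfeiler–Leman equivalence. The first of them also encodes a computation by linear equations. All these theorems concern an exact number of pebbles. They make no claim about the same instances when Spoiler has more pebbles, which is what a comparison with stronger hierarchies requires.

It is known that the hierarchies need high levels on templates without bounded width [Gri01, Sch08, ABD09, AO19]. It is also known that formulas refutable at level $k$ may need refutations of size $n^{\Omega(k)}$ [ALN16, LN17]. Neither fact bounds the time needed to decide whether a refutation exists. Hardness of proof search, as in [AM20], assumes P $\neq$ NP.

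Several ingredients of our proof come from earlier work.

- Compressing variables by an expander is Razborov's hardness condensation [Raz16], which Berkholz and Nordström applied to pebble games [BN23]. Layered expanding systems of equations appear in [GLN25].
- Our programs are a form of intersection of tree automata, for which Swernofsky and Wehar proved unconditional lower bounds [SW15]. We need, in addition, that the reachable tuples of states form an expander.
- Lemma 10 adapts the lossless expanders of [Gol24, CRT23]. Lemma 15 is related to the recursive hashing of [CPT15].
- The minimality argument in Lemma 12 is inspired by the analysis of lifted and balanced product codes [PK22, LH22].

The main new step is a gadget that does the job of the one-way switches of [Gro99, KP03, Ber13] and keeps working against a nearly linear number of pebbles.

### 1.2. Further Applications in Proof Complexity and Finite Model Theory

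Resolution width is characterized by the consistency test for 3-SAT [AD08]. By Theorem 2, the resolution width of a 3-CNF formula of size $n$ is EXPTIME-hard to approximate within $n^{1-\varepsilon}$.

Let $\mathsf L^k$ be $k$-variable first-order logic and let $\mathsf C^k$ be its extension by counting. Equivalence in $\mathsf C^{k+1}$ is $k$-dimensional Weisfeiler–Leman equivalence [CFI92]. The complexity of equivalence in both logics was the closing question of [Ber13]. We obtain lower bounds for every equivalence relation between the two, with a large gap in the number of variables.

**Corollary 4.** *Consider pairs of vertex-coloured graphs of total size $n$, with colour classes of size at most 4.*

1. *There is a $\delta>0$ such that, for all sufficiently large fixed $k$, pairs distinguished in $\mathsf L^k$ cannot be separated from pairs equivalent in $\mathsf C^{\lfloor n^\delta\rfloor}$ in time $O(n^{\delta k})$, in the sense of Theorem 1.*
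2. *For $0<\varepsilon<1/2$, separating pairs distinguished in $\mathsf L^{\lfloor n^\varepsilon\rfloor}$ from pairs equivalent in $\mathsf C^{\lfloor n^{1-\varepsilon}\rfloor}$ is EXPTIME-hard.*

### 1.3. The Four Tests

Let $A$ and $B$ be the universes of $\mathbf A$ and $\mathbf B$. For a partial map $h$ from $A$ to $B$, let $[h]\colon B^A\to\{0,1\}$ be the indicator of the total maps extending $h$. Let $J_k$ be the real span of all $[h]$ with $|h|\le k$. Call $h$ *forbidden* if it is not a partial homomorphism. Level $k$ of a test accepts if the following object exists.

- **Consistency.** A nonempty family of partial homomorphisms of size at most $k$, closed under restriction, in which every member of size less than $k$ extends to any given element of $A$. This is a winning strategy for Duplicator in the existential $k$-pebble game [KV00]. If there is none, Spoiler wins.
- **Sherali–Adams.** A linear map $\Lambda\colon J_k\to\mathbb R$ with $\Lambda(1)=1$, such that for $|h|\le k$ the value $\Lambda([h])$ is nonnegative, and is zero if $h$ is forbidden.
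- **Polynomial calculus.** A subspace $I\subseteq J_k$ with $1\notin I$ and $(I\cap J_{k-1})\cdot J_1\subseteq I$ that contains $[h]$ for all forbidden $h$ with $|h|\le k$.
- **Sum-of-squares.** A linear map $\Lambda\colon J_{2k}\to\mathbb R$ with $\Lambda(1)=1$, with $\Lambda(\varphi^2)\ge0$ for all $\varphi\in J_k$, and with $\Lambda([h])=0$ for all forbidden $h$ with $|h|\le 2k$.

Conventions that change the levels by a constant factor do not affect our results. Polynomial calculus in positive characteristic is treated in Section 3.5.

All four tests accept when a homomorphism exists. A sum-of-squares functional is a Sherali–Adams functional, because $[h]^2=[h]$. As in [Ber18], it also yields a subspace for the polynomial calculus, namely $I=\{\varphi\in J_k\mid\Lambda(\varphi^2)=0\}$. This follows from Cauchy–Schwarz and the identity $\varphi^2=\sum_b(\varphi\cdot[a\mapsto b])^2$. Finally, $\{h\mid\Lambda([h])>0\}$ and $\{h\mid[h]\notin I\}$ are winning strategies, because $[h]=\sum_b[h\cup\{a\mapsto b\}]$ for $a$ outside the domain of $h$. So the tests are ordered as claimed, and Corollary 3 follows from the two theorems.

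## 2. Equations, Programs and Proof of Theorems 1 and 2

In this section we introduce the two ends of the reduction, state three lemmas, and derive the theorems from them.

Fix a prime $p$. We identify an equation $f=\beta$ over $\mathbb F_p$ with the affine form $f-\beta$. The *weight* $|f|$ of a form is the number of variables with nonzero coefficient. We use the same notation for the support size of other formal linear combinations.

**Definition 5.** For a set $\mathcal S$ of affine forms, $\langle\mathcal S\rangle_K$ is the least set that contains $0$ and all members of $\mathcal S$ of weight at most $K$, and that contains every linear combination of two of its members which has weight at most $K$. The *width* of $\mathcal S$ is the least $K$ with $1\in\langle\mathcal S\rangle_K$, or $\infty$ if there is none. A system is *ternary* if each of its equations has one, two or three variables.

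Maps $h_1,\dots,h_D$ on a set $W$ are *$(R,\gamma)$-expanding* if

$$\sum_{j=1}^D|h_j(S)|\ge(1-\gamma)D|S|\qquad\text{for all }S\subseteq W\text{ with }|S|\le R.$$

If $R\ge2$ and $\gamma<1/2$, the combined map $(h_1,\dots,h_D)$ is then injective. From now on $\gamma<1/4$ denotes an absolute constant, which is fixed in Section 3.1.

**Definition 6.** A *program* has a number $D$ of *threads*, a group $G=\mathbb F_2^s$, a set of *states* $\Omega=\Omega_0\times G$, and an element $o\in\Omega_0$. The group acts on $\Omega$ by addition in the second component, and on $\Omega^D$ diagonally.

The program also has *predicates*, among them Start and Goal, and *rules* $\rho\colon X_1\wedge X_2\to X_0$. The premises may coincide, and Goal is never a premise. Each rule comes with tables for maps $\rho^1,\dots,\rho^D\colon\Omega\to\Omega$ that commute with the action of $G$.

Let $\bar o=((o,0),\dots,(o,0))$. The sets $T_X\subseteq\Omega^D$ are the least sets such that

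- $\bar o+g\in T_{\rm Start}$ for all $g\in G$, and
- for each rule, $\bar\omega\in T_{X_1}\cap T_{X_2}$ implies $\rho(\bar\omega):=(\rho^1\omega_1,\dots,\rho^D\omega_D)\in T_{X_0}$.

The program *accepts* if $\bar o\in T_{\rm Goal}$ and *rejects* if $T_{\rm Goal}=\emptyset$. It is *expanding* if the $D$ coordinate projections are $(|G|,\gamma)$-expanding on $T=\bigcup_XT_X$.

Every $T_X$ is invariant under $G$.

Our one-tape machines are deterministic and never move left of the first cell. Let $M$ be such a machine and let $|x|<2^\ell$. A program *simulates* $(M,x,\ell)$ if it accepts whenever $M$ accepts $x$ in fewer than $2^\ell$ steps, and rejects whenever $M$ rejects $x$ in fewer than $2^\ell$ steps.

**Lemma 7.** *Write $R=2^s$ and $N=|M|+|x|+\ell+s$. All constants hidden below are absolute.*

**(a)** *For every fixed integer $u\ge1$, one can compute in time polynomial in $N$ and $R$ an expanding program that simulates $(M,x,\ell)$. It has $|G|=R$, $N^{O(1)}$ rules, $N^{O(u)}$ threads and at most $N^{O(u)}R^{1+1/u}$ states.*

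**(b)** *For every fixed integer $\lambda\ge1$ and all sufficiently large $s$, there is a string $\theta$ of length at most $R^3$ with the following property. Given $\theta$ and any $M$ and $x$, one can compute in time $(NR)^{O(1)}$ an expanding program that simulates $(M,x,\lambda s)$. It has $|G|=R$ and $O(\lambda)$ threads.*

**Lemma 8 (Main Lemma).** *There is a constant $c$ such that every expanding program with $D$ threads, $m\ge1$ rules and $|G|=2^s\ge c$ can be translated in polynomial time into a ternary system $\mathcal S$ over $\mathbb F_p$ with the following properties.*

- *If the program accepts, then $\mathcal S$ has width at most $cD$.*
- *If the program rejects, then $\mathcal S$ has width greater than $|G|/(cD)$.*
- *The system has $O(mD|\Omega|s^2)$ equations.*

**Lemma 9.** *For every template $\mathbf B$ without bounded width there are a prime $p$, a constant $c$, and a polynomial-time translation of ternary systems $\mathcal S$ over $\mathbb F_p$ into structures $\mathbf A$ of size $O(|\mathcal S|)$ such that, for all $k\ge1$:*

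- *if $\mathcal S$ has width at most $k$, then the $ck$-consistency test rejects $\mathbf A$;*
- *if $\mathcal S$ has width greater than $ck$, then level $k$ of sum-of-squares accepts $\mathbf A$.*

Lemmas 8 and 9 are proved in Section 3, and Lemma 7 in Section 4. Both conclusions of Lemma 9 survive padding $\mathbf A$ with isolated elements. For the second, give the new elements a fixed value.

We do not know how to compute the string $\theta$ efficiently. The proof of Theorem 1 avoids this by placing $\theta$ in the input on which we diagonalize.

*Proof of Theorem 1.* Let $x$ consist of the code of a machine $M$ and the string $\theta$. Apply Lemmas 7(b), 8 and 9 to $(M,x,\lambda s)$, and pad the result to size at least $R$. Call this structure $\mathbf A_x$. There are constants $c_1,c_2\ge1$, depending only on $\mathbf B$, such that the following hold for fixed $M$ and $\lambda\ge4$ and all large $s$.

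1. $\mathbf A_x$ is computed in time $R^{c_2}$ and has size $n\le R^{c_2}$.
2. If $M$ accepts $x$ in fewer than $R^\lambda$ steps, then the $c_1\lambda$-consistency test rejects $\mathbf A_x$.
3. If $M$ rejects $x$ in fewer than $R^\lambda$ steps, then level $\lfloor\sqrt R\rfloor$ of sum-of-squares accepts $\mathbf A_x$.

Put $\delta=1/(8c_1c_2)$ and $\lambda=\lfloor k/c_1\rfloor$. Suppose that an algorithm $\mathbb A$ performs the task in the theorem in time $O(n^{\delta k})$. Let $M^*$ be a one-tape machine that, on input $x$, computes $\mathbf A_x$, runs $\mathbb A$ on it, and returns the same answer.

Run $M^*$ on the input $x$ made of its own code and $\theta$. By the quadratic simulation of several tapes on one, this takes $O(R^{2c_2}+R^{2c_2\delta k})$ steps. For large $k$ both exponents are less than $\lambda$, so for large $s$ the machine halts in fewer than $R^\lambda$ steps. If it accepts, then $\mathbb A$ rejects $\mathbf A_x$ by item 2. If it rejects, then $\mathbb A$ accepts $\mathbf A_x$ by item 3, since $n^\delta\le\sqrt R$. Both cases contradict the definition of $M^*$. ∎

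*Proof of Theorem 2.* We may assume that $\varepsilon$ is rational. Let $M$ decide a language in EXPTIME in fewer than $2^\ell$ steps, where $\ell\ge|x|$ is polynomial in $|x|$. Put $u=\lceil4/\varepsilon\rceil$ and $s=\lceil e\log_2|x|\rceil$ for a constant $e$. Apply Lemmas 7(a), 8 and 9.

The resulting structure has size at most $N^{O(u)}R^{1+\varepsilon/4}$. If $M$ accepts, consistency rejects it at level $N^{O(u)}$. Otherwise sum-of-squares accepts it at level $R/N^{O(u)}$. Choose $e$ so large that all these factors $N^{O(u)}$ are at most $R^{\varepsilon/4}$ for long inputs $x$. Pad the structure to size $n=\lceil R^{1+\varepsilon/2}\rceil$. For long inputs we have $R^{\varepsilon/4}\le n^\varepsilon$ and $R^{1-\varepsilon/4}\ge n^{1-\varepsilon}$. The reduction takes polynomial time because $R$ is polynomial in $|x|$. ∎

## 3. The Reduction

A program can reach far more tuples than we can afford variables. We therefore represent a tuple by a sum of $D$ variables, one from each thread. Reaching the tuple corresponds to deriving that this sum is zero.

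Each rule is implemented separately in each thread. It equates one variable for its conclusion with a sum of many variables for its premises. The premise variables are chosen by an expander, so that a small combination of these equations contains many more premise variables than conclusion variables. We show that the premise variables can only be cancelled by applying the rule in most threads at once, to tuples that satisfy both premises.

The expander moves states within their $G$-orbits. This is why it adds only a factor $O(s^2)$ to the size.

### 3.1. The Expander

Let $\eta=1/32$.

**Lemma 10.** *There is a constant $d\ge1/\eta$ such that, for $G=\mathbb F_2^s$ with $s\ge7$, one can construct in polynomial time a set $Y$ of size $O(s^2)$ and $d$-element sets $\Gamma(y,i)\subseteq Y\times G$, for $y\in Y$ and $i\in[3]$, with the following property. Join each left vertex $(y,i,g)\in Y\times[3]\times G$ to the right vertices $(y',g+a)$ with $(y',a)\in\Gamma(y,i)$. Then every right vertex has degree at most $6d$, and every set $S$ of at most $|G|$ left vertices has at least $(1-\eta)d|S|$ neighbours.*

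*Proof.* Put $d_1=4/\eta=128$. By [CRVW02] there are constants $d_0$ and $\alpha>0$ such that for all large $\Delta$ one can construct, in polynomial time, the following bipartite graph $\Gamma_0$. It has $\Delta$ left vertices of degree $d_0$ and at most $\Delta/(6d_1)$ right vertices, and every set $S$ of at most $\alpha\Delta$ left vertices has at least $(1-\eta/2)d_0|S|$ neighbours.

Let $d=d_0d_1$. Split the right vertices into as few vertices of degree at most $6d$ as possible. This preserves expansion and leaves a right side $V_0$ of size at most $\Delta/(3d_1)$.

Put $\xi=\alpha/d_1^2$. By [AGHP92] one can construct a family $(a_y)_{y\in Y}$ in $G$, with $|Y|=O(s^2)$, on which every nontrivial character has average of absolute value at most $\xi$. Repeat the family if necessary, so that $\Delta:=3|Y|$ is large enough for $\Gamma_0$ and at least $1/(\alpha\xi)$. Identify the left side of $\Gamma_0$ with $Y\times[3]$, and identify $[d_1]\times V_0$ with a subset of $Y$. View $G$ as a field, choose distinct $\beta_1,\dots,\beta_{d_1}\in G$, and set

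$$\Gamma(y,i)=\{((t,v),\beta_ta_y)\mid t\in[d_1],\ v\in\Gamma_0(y,i)\}.$$

The degree bounds are immediate.

Say that $(y,i,g)$ *visits* the $d_1$ sites $(t,g+\beta_ta_y)$. Each site has exactly one visitor for each pair $(y,i)$. The visitors of a site are joined by a copy of $\Gamma_0$ to right vertices that belong to this site alone.

Fix $S$ with $|S|\le|G|$. Call a site *heavy* if more than $\alpha\Delta$ members of $S$ visit it, and let $B_t=\{g\mid(t,g)\text{ is heavy}\}$. Then $|B_t|\le|S|/(\alpha\Delta)\le\xi|G|$. For $t\ne t'$, the family $((\beta_t-\beta_{t'})a_y)_y$ also has bias at most $\xi$. By the expander mixing lemma for its Cayley graph, the number of left vertices whose $t$-th and $t'$-th sites are both heavy is at most

$$\Delta\Big(\frac{|B_t||B_{t'}|}{|G|}+\xi\sqrt{|B_t||B_{t'}|}\Big)\le\frac{2\xi|S|}{\alpha}=\frac{2|S|}{d_1^2}.$$

Since $h\le1+\binom h2$ for all integers $h\ge0$, the members of $S$ make at most $2|S|$ visits to heavy sites. At all other sites $\Gamma_0$ expands. Hence $S$ has at least $(1-\eta/2)d_0(d_1-2)|S|\ge(1-\eta)d|S|$ neighbours. ∎

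We now fix the constants

$$C=65d^3\qquad\text{and}\qquad\gamma=\frac{\eta}{2C}.$$

### 3.2. Rule Gadgets

We may assume that every predicate occurs at most three times as a premise. To achieve this, give each occurrence of $X$ its own copy of $X$. Generate the copies from $X^{(0)}=X$ by rules $X^{(i)}\wedge X^{(i)}\to X^{(i+1)}$ with identity maps. This triples the number of rules and leaves $T$ unchanged. Number the occurrences of each predicate, and let $i(\rho,\nu)\in[3]$ be the number of the $\nu$-th premise of $\rho$.

The system has a variable $(X,y,j,\omega)$ for every predicate $X$, every $y\in Y$, every thread $j$ and every state $\omega$. A *gadget* is a tuple $e=(\rho,y,j,\omega)$, where $\rho\colon X_1\wedge X_2\to X_0$ is a rule. It has a head and two *arms*:

$$\operatorname{head}e=(X_0,y,j,\rho^j\omega),\qquad \operatorname{arm}_\nu e=\sum_{(y',a)\in\Gamma(y,i(\rho,\nu))}(X_\nu,y',j,\omega+a)\quad(\nu=1,2).$$

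Put $\operatorname{body}e=\operatorname{arm}_1e+\operatorname{arm}_2e$ and $\partial e=\operatorname{head}e-\operatorname{body}e$. We extend these operators linearly to combinations of gadgets.

For the analysis we also use *lifted variables* $(X,y,\bar\omega)$ and *lifted gadgets* $(\rho,y,\bar\omega)$, where $\bar\omega\in\Omega^D$. Heads, arms and bodies of lifted gadgets are given by the same formulas, with $\rho(\bar\omega)$ and $\bar\omega+a$. The linear map $\pi_j$ replaces $\bar\omega$ by $(j,\omega_j)$. We put $\mu=\sum_j\pi_j$. All these maps commute with head, body and $\partial$.

A lifted variable $(X,y,\bar\omega)$ is *true* if $\bar\omega\in T_X$. A lifted gadget is *true* if $\bar\omega\in T_{X_1}\cap T_{X_2}$. The head of a true lifted gadget is true. By $G$-invariance, so are all variables in its arms.

Let $\mathcal F$ consist of the forms $\partial e$ for all gadgets $e$, together with the *start forms* $\mu({\rm Start},y,\bar o+g)$ for $y\in Y$ and $g\in G$. Put $k_0=(2d+1)D$.

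**Lemma 11.** *If $v$ is a true lifted variable, then $\mu v\in\langle\mathcal F\rangle_{k_0}$.*

*Proof.* We use induction on the generation of the sets $T_X$, adding a whole $G$-orbit at a time. The base case consists of the start forms. In the inductive step, $v$ is the head of a true lifted gadget $\hat e$ whose arm variables $v_1,\dots,v_{2d}$ satisfy the claim. Then

$$\mu v=\sum_j\partial\pi_j\hat e+\sum_i\mu v_i.$$

All summands are in $\langle\mathcal F\rangle_{k_0}$, and together they mention at most $k_0$ variables. So they can be added one at a time. ∎

### 3.3. The One-Way Property

We first record the two kinds of expansion that we have.

For a fixed predicate, thread and $G$-orbit of states, the arms correspond to distinct left vertices in Lemma 10. Hence any $h\le|G|$ arms contain at least $(1-\eta)dh$ distinct variables. Call a variable *private* if it lies in exactly one of these arms. Every other variable is counted at least twice among the $dh$ incidences, which gives:

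**(A)** Among $h\le|G|$ arms, at most $2\eta dh$ incidences involve variables that are not private. In particular, every combination $E$ of gadgets with $2|E|\le|G|$ satisfies $|\operatorname{body}E|\ge(1-2\eta)\,2d|E|\ge d|E|$.

Next, let $\mathcal M$ be a set of lifted variables and lifted gadgets whose tuples lie in $T$. Call a member *$j$-ambiguous* if another member has the same image under $\pi_j$. The number of such members is at most $2(|\mathcal M|-|\pi_j\mathcal M|)$. Applying the expansion of the program separately for each label $(X,y)$ or $(\rho,y)$ gives:

**(B)** If $|\mathcal M|\le|G|$, then the numbers of $j$-ambiguous members, summed over $j$, total at most $2\gamma D|\mathcal M|$. In particular, every combination $z$ of at most $|G|$ true lifted variables satisfies $|\mu z|\ge D|z|/2$.

A *certificate* for a linear form $f$ is a pair $(E,z)$ with

$$f=\partial E+\mu z,$$

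where $E$ is a combination of gadgets and $z$ is a combination of at most $|G|$ true lifted variables. By (B), every certificate satisfies

$$D|z|\le2|f|+2(2d+1)|E|.\tag{1}$$

The part $E$ measures how far $f$ is from a sum of forms that the program justifies. The next lemma shows that this error cannot accumulate during a derivation. Put $K=\lfloor|G|/(4C)\rfloor$, which is at least 1 for large $G$.

**Lemma 12.** *If $f$ has a certificate with $|E|\le K$, then it has one with $|E|\le|f|/2$.*

*Proof.* Choose a certificate $(E,z)$ with $|E|$ minimal, and suppose that $|f|<2|E|$. Put $r=\operatorname{head}E-f$. Using (1), we have

$$\operatorname{body}E=\mu z+r,\qquad|r|\le3|E|\le3\eta d|E|,\qquad D|z|\le5d|E|.\tag{2}$$

Write $E_j$ and $r_j$ for the parts of $E$ and $r$ in thread $j$. We will lift most of one $E_j$ to true lifted gadgets and subtract the result in all threads.

Let $\mathcal L$ be the set of lifted gadgets with an arm that meets $\operatorname{supp}z$. Let $\mathcal V$ consist of $\operatorname{supp}z$ and all variables in the arms of members of $\mathcal L$. Put $\mathcal M=\mathcal L\cup\mathcal V$. By $G$-invariance, all tuples occurring in $\mathcal M$ lie in $T$. The degree bound of Lemma 10 gives $|\mathcal L|\le6d|z|$. So $|\mathcal M|\le(1+6d+12d^2)|z|\le13d^2|z|$, and therefore

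$$D|\mathcal M|\le C|E|\le|G|.\tag{3}$$

Let $a_j$ be the number of $j$-ambiguous members of $\mathcal M$. By (B) and (3),

$$\sum_ja_j\le\eta|E|.\tag{4}$$

Call a gadget in $\operatorname{supp}E_j$ *stray* if it is not the $\pi_j$-image of a true member of $\mathcal L$.

**Claim.** *There are at most $8\eta|E|$ stray gadgets in total.*

*Proof of the claim.* Consider the $2|E|$ arms of the gadgets in $\operatorname{supp}E$. Call an arm in thread $j$ *covered* if it meets $\pi_j(\operatorname{supp}z)$. A private variable of an uncovered arm occurs in $\operatorname{body}E$ but not in $\mu z$, so it occurs in $r$. Each arm has $d$ variables. By (A) and (2), the number of uncovered arms is thus at most

$$\frac{4\eta d|E|+|r|}{d}\le7\eta|E|.$$

Now let both arms of $e=(\rho,y,j,\omega)$ be covered. For each $\nu\in\{1,2\}$ there are $(y',a)\in\Gamma(y,i(\rho,\nu))$ and $(X_\nu,y',\bar\tau)\in\operatorname{supp}z$ with $\tau_j=\omega+a$. The lifted gadget $\hat e_\nu=(\rho,y,\bar\tau-a)$ belongs to $\mathcal L$ and projects to $e$. Its tuple lies in $T_{X_\nu}$, because $z$ is supported on true variables.

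If $\hat e_1=\hat e_2$, this lifted gadget is true and $e$ is not stray. Otherwise $e$ is the image of a $j$-ambiguous member of $\mathcal M$. By (4), this happens for at most $\eta|E|$ gadgets. ⊣

For each $j$, delete the stray gadgets from $E_j$ and replace every other gadget by a true preimage in $\mathcal L$, keeping its coefficient. Call the result $F_j$. Then $E_j-\pi_jF_j$ is the stray part of $E_j$, and (2) gives

$$\pi_j(\operatorname{body}F_j-z)=r_j-\operatorname{body}(E_j-\pi_jF_j).$$

The form $\operatorname{body}F_j-z$ is supported on $\mathcal V$, so $\pi_j$ lowers its weight by at most $a_j$. Summing over $j$, and using (2), (4) and the claim, we get

$$\sum_j|\operatorname{body}F_j-z|\le3\eta d|E|+2d\cdot8\eta|E|+\eta|E|\le20\eta d|E|.$$

Let $F$ be an $F_j$ with the smallest summand. Put

$$E'=E-\mu F,\qquad z'=z+\partial F.$$

Then $f=\partial E'+\mu z'$. The support of $z'$ consists of true lifted variables, each of which lies in $\mathcal V$ or is the head of a member of $\mathcal L$. So $|z'|\le|\mathcal M|\le|G|$, and $(E',z')$ is a certificate.

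By (3) we have $2|E'|\le2(1+C)|E|\le|G|$, so (A) applies to $E'$. Since $\operatorname{body}E'=r+\mu(z-\operatorname{body}F)$, we obtain

$$d|E'|\le|r|+D\,|z-\operatorname{body}F|\le23\eta d|E|<d|E|.$$

This contradicts the minimality of $|E|$. ∎

### 3.4. Proof of the Main Lemma

*Proof of Lemma 8.* Fix $y_0\in Y$ and let $f^*=\mu({\rm Goal},y_0,\bar o)$, a form of weight $D$. Let $\mathcal S_0=\mathcal F\cup\{f^*-1\}$. If the program accepts, then $\mathcal S_0$ has width at most $k_0$ by Lemma 11.

We show by induction that every $f\in\langle\mathcal F\rangle_K$ has a certificate with $|E|\le|f|/2$. By (1), such a certificate has $|z|\le(2d+3)K\le|G|/2$. Members of $\mathcal F$ have certificates with $|E|\le1$. For a linear combination of two earlier forms, the same combination of their certificates has $|E|\le K$ and $|z|\le|G|$. In both cases Lemma 12 completes the step.

Suppose that the program rejects. Then no lifted Goal variable is true, and no Goal variable occurs in a body. In a certificate for $f^*$, all $D$ variables of $f^*$ must therefore be heads of gadgets in $E$. This forces $|E|\ge D$, so $f^*\notin\langle\mathcal F\rangle_K$.

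The linear map $f+\beta\mapsto f+\beta f^*$ on affine forms fixes $\mathcal F$, sends $f^*-1$ to $0$ and sends $1$ to $f^*$. It raises weights by at most $D$. Hence, if the program rejects, $\mathcal S_0$ has width greater than $K-D$.

To obtain the ternary system $\mathcal S$, replace each equation $\sum_{i=1}^t\alpha_ix_i=\beta$ of $\mathcal S_0$ by

$$w_1=\alpha_1x_1,\qquad w_i=w_{i-1}+\alpha_ix_i\quad(2\le i\le t),\qquad w_t=\beta,$$

with fresh variables $w_i$. The original equations can be derived in width $k_0+1$. Conversely, substituting partial sums for the $w_i$ multiplies weights by at most $k_0$. So $\mathcal S$ has width at most $k_0+1$ if the program accepts, and greater than $(K-D)/k_0$ if it rejects. Since its width is at least 1, the stated bounds hold for a suitable $c$.

There are $O(mD|\Omega||Y|)$ gadget equations of constant length, and $|Y||G|+1$ further equations of length $D$. This gives the bound on the size, and the construction takes polynomial time. ∎

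### 3.5. From Equations to Templates and Graphs

The arguments in this subsection are standard [Gri01, Sch08, ABD09, AO19, CFI92]. We include them because we need both directions with linear bounds.

Let $\mathbf L_p$ be the template on $\mathbb F_p$ with a relation for each equation $\alpha_1x_1+\alpha_2x_2+\alpha_3x_3=\beta$ whose left side is nonzero. A ternary system is an instance of CSP($\mathbf L_p$), where short equations repeat a variable with coefficient zero.

**Lemma 13.** *Let $\mathcal S$ be a ternary system on the variables $V$.*

**(i)** *If $\mathcal S$ has width at most $k$, then Spoiler wins the existential $2k$-pebble game on $\mathcal S$ and $\mathbf L_p$.*

**(ii)** *Let $\mathcal S$ have width greater than $K\ge3$. Then there are nonempty sets $\mathcal H_U\subseteq\mathbb F_p^U$ of partial homomorphisms, for $U\subseteq V$ with $|U|\le K$, such that restriction maps $\mathcal H_{U'}$ onto $\mathcal H_U$ whenever $U\subseteq U'$. Moreover, there is a linear functional $\Lambda$ that averages each function of the variables $U$ over $\mathcal H_U$. It satisfies $\Lambda(\varphi^2)\ge0$ whenever $\varphi$ is a sum of real functions of at most $K/2$ variables each.*

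*Proof.* (i) Suppose that Duplicator has a winning strategy. By induction, each of its members satisfies every equation in $\langle\mathcal S\rangle_k$ whose variables lie in its domain. For the inductive step, restrict the member to the variables of the conclusion and extend it to the at most $2k$ variables of the two premises. So the empty map satisfies $1=0$, a contradiction.

(ii) Call a linear form $f$ *fixed* if $f-\beta\in\langle\mathcal S\rangle_K$ for some $\beta$. This value $\beta(f)$ is unique. The fixed forms on $U$ form a subspace on which $\beta$ is linear. Let $\mathcal H_U$ be the nonempty affine space of assignments that give each of them its value. The forms constant on $\mathcal H_U$ are exactly the fixed forms on $U$. This implies the restriction property.

Let $\zeta=e^{2\pi i/p}$ and $\chi_f(h)=\zeta^{f(h)}$. For $|f|\le K$, put $\Lambda(\chi_f)=\zeta^{\beta(f)}$ if $f$ is fixed, and $\Lambda(\chi_f)=0$ otherwise. This is the average of $\chi_f$ over $\mathcal H_U$ for every $U$ containing the variables of $f$.

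On forms of weight at most $K/2$, the relation "$f-g$ is fixed" is an equivalence relation. Choose a representative $f_Q$ in each class $Q$. Then

$$\Lambda\Big(\Big|\sum_f\alpha_f\chi_f\Big|^2\Big)=\sum_Q\Big|\sum_{f\in Q}\alpha_f\zeta^{\beta(f-f_Q)}\Big|^2\ge0.\tag{5}$$

This proves the last assertion. ∎

*Proof of Lemma 9.* By the bounded width theorem [BK14], in the form given in [BKW17], $\mathbf B$ pp-constructs $\mathbf L_p$ for some prime $p$. This means that there are an integer $r$, maps $\iota\colon\mathbb F_p\to B^r$ and $\kappa\colon B^r\to\mathbb F_p$, and for each relation $Q$ of $\mathbf L_p$ a primitive positive formula $\phi_Q(\bar x_1,\bar x_2,\bar x_3)$ over $\mathbf B$, possibly with equality, such that

- $\iota$ maps triples in $Q$ to solutions of $\phi_Q$, and
- $\kappa$ maps solutions of $\phi_Q$ to triples in $Q$.

Take a block of $r$ elements for each variable of $\mathcal S$. For each equation, add fresh elements for the quantified variables of its formula, and add the atoms of the formula. Contracting all equality atoms gives $\mathbf A$.

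Suppose that Duplicator wins on $\mathbf A$ and $\mathbf B$ with $ck$ pebbles, where $c$ is large. Applying $\kappa$ to her answers on blocks gives a strategy with $2k$ pebbles on $\mathcal S$ and $\mathbf L_p$. It respects each equation, because she can extend her answers to the elements added for that equation. With Lemma 13(i), this proves the first assertion.

For the second, apply Lemma 13(ii) with $K=ck$. For each element $a$ before the contraction, we define a function $\Psi_a\colon\mathbb F_p^V\to B$ that depends on a set $U_a$ of at most three variables. On the block of $x$ we use $\iota(h(x))$. On the fresh elements of an equation we use witnesses for its formula, chosen as a function of the values of its variables. If these values violate the equation, the choice is arbitrary. Thus every atom holds under every assignment that satisfies the equation it came from.

If $a$ and $a'$ are joined by a path of equality atoms, then $\Psi_a=\Psi_{a'}$ on $\mathcal H_{U_a\cup U_{a'}}$. This follows by induction on the length of the path, by extending the assignment to the variables of the equation that contributed the last atom.

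Choose a representative for each element of $\mathbf A$. The functions of the representatives define a map $\Psi\colon\mathbb F_p^V\to B^A$. Every tuple in a relation of $\mathbf A$ is sent into the corresponding relation of $\mathbf B$ by all assignments in $\mathcal H_U$, where $U$ collects the variables of its representatives. To see this, extend the assignment to the variables of the equation that contributed the tuple, and use the previous paragraph.

It follows that for every forbidden $g$ with $|g|\le2k$, the function $[g]\circ\Psi$ depends on a set $U$ of at most $6k$ variables and vanishes on $\mathcal H_U$. So $\varphi\mapsto\Lambda(\varphi\circ\Psi)$ is a sum-of-squares functional of level $k$. ∎

*Remark.* The same $\mathbf A$ is accepted by level $k$ of the polynomial calculus over every field of characteristic different from $p$; compare [BGIP01]. Adjoin a primitive $p$-th root of unity $\zeta$. Let $I_0$ consist of all $\sum_{|f|\le3k}\alpha_f\chi_f$ for which every inner sum on the right of (5) is zero. Then $1\notin I_0$. Multiplication by a character preserves $I_0$ as long as the weights stay at most $3k$, because it preserves differences of forms. Also, $I_0$ contains every function of a set $U$ of at most $3k$ variables that vanishes on $\mathcal H_U$, because characters from different classes are linearly independent there. Hence $\{\varphi\in J_k\mid\varphi\circ\Psi\in I_0\}$ is the required subspace. Since 3-SAT pp-constructs every $\mathbf L_p$, our bounds for 3-SAT hold for the polynomial calculus over every field.

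*Proof of Corollary 4.* We take $p=2$ and replace Lemma 9 in the proofs of the theorems by the following translation.

The graph $H(\mathcal S)$ has vertices $(x,0)$ and $(x,1)$ of colour $x$ for each variable $x$. For each equation $e$ and each solution $\alpha$ of $e$, it has a vertex $(e,\alpha)$ of colour $e$, adjacent to the vertices $(x,\alpha(x))$. Let $\mathcal S^0$ be the homogeneous version of $\mathcal S$. We output $H(\mathcal S^0)$ and $H(\mathcal S)$, and pad with isolated vertices of fresh colours.

If Duplicator wins the existential $(2k+1)$-pebble game on these graphs, then her answers to the vertices $(x,0)$ win the $2k$-pebble game on $\mathcal S$ and $\mathbf L_2$. Indeed, the spare pebble on $(e,0)$ enforces $e$. By Lemma 13(i), width at most $k$ therefore implies that $\mathsf L^{2k+1}$ distinguishes the graphs.

If the width exceeds $3k$, then Duplicator wins the bijective $k$-pebble game, which characterizes $\mathsf C^k$ [Hel96]. She maintains some $h\in\mathcal H_U$, where $U$ contains the variables of the pebbled colours. For each colour class, she extends $h$ to its variables and maps the class by adding this extension. This preserves adjacency among the pebbled vertices. ∎

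## 4. Constructing Expanding Programs

It remains to prove Lemma 7. We first describe the computation on uncompressed addresses, and then hash the addresses in two ways.

### 4.1. Shift Programs

In a *shift program*, the predicates denote subsets of $\mathbb F_2^L$. They are the least sets such that Start contains $0$ and a list of rules holds, each of the form

$$w\in X_1\cap X_2\ \Longrightarrow\ w+a\in X_0$$

for a constant $a\in\mathbb F_2^L$. It accepts if $0\in{\rm Goal}$ and rejects if Goal is empty. Again Goal is never a premise.

**Lemma 14.** *A shift program with $L=2\ell$ that simulates $(M,x,\ell)$ can be computed in time polynomial in $|M|+|x|+\ell$.*

*Proof.* Rules express unions and intersections directly. A subcube is generated from Start by at most $2L$ rules, one coordinate at a time.

Read $w$ as a pair $(t,i)$ of $\ell$-bit numbers. Incrementing a number is the addition of a constant vector once its number of trailing ones is fixed, and this condition defines a subcube. Decrementing is analogous. Hence we can define the image of a predicate under $i\mapsto i\pm1\bmod2^\ell$, and under $t\mapsto t+1$ for $t<2^\ell-1$.

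For each possible cell content $\alpha$, including the state if the head is on the cell, take a predicate $Z_\alpha$. The initial configuration is described by $|x|+O(\ell)$ subcubes. The content of cell $i$ at time $t+1$ is a function of the contents of cells $i-1$, $i$ and $i+1$ at time $t$, where halting configurations repeat. The operations above express this function. By induction on $t$, we have $(t,i)\in Z_\alpha$ exactly if cell $i$ has content $\alpha$ at time $t$.

Finally, let Acc contain $Z_\alpha$ for all accepting $\alpha$ and be closed under the addition of unit vectors. Put ${\rm Goal}={\rm Acc}\cap{\rm Start}$. ∎

### 4.2. Linear Hashing

We use the following theorem of Guruswami, Umans and Vadhan [GUV09, Theorem 3.3]. Let $P$ be an irreducible polynomial of degree $b$ over $\mathbb F_q$. For $y\in\mathbb F_q$, define on polynomials $f$ of degree less than $b$ the map

$$h_y(f)=\big((f^{t^i}\bmod P)(y)\big)_{0\le i<e}\in\mathbb F_q^e.$$

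Then these $q$ maps are $(t^e,\,bte/q)$-expanding. If $q$ and $t$ are powers of two, the maps are $\mathbb F_2$-linear, and $P$ can be found in deterministic polynomial time [Sho90].

*Proof of Lemma 7(a).* Put $b=L+s$, and identify $\mathbb F_2^L\times G$ with the polynomials of degree less than $b$ with coefficients in $\mathbb F_2$. Let $\kappa$ be the least power of two with $\kappa\ge2bs/\gamma$. Put $t=\kappa^u$, $q=\kappa^{u+1}$ and $e=\lceil\log_tR\rceil\le s$. The maps $h_y$ are then $(R,\gamma/2)$-expanding. Their range $\Omega=\mathbb F_q^e$ has size at most $(tR)^{1+1/u}$.

A linear map that is not injective on $\{0\}\times G$ at least halves this set. By expansion, at most $\gamma q\le q/2$ of the maps do so. Discard them. The remaining maps $h_1,\dots,h_D$ are $(R,\gamma)$-expanding. After a change of basis for each map, we have $\Omega=\Omega_0\times G$ and $h_j(0,g)=(0,g)$. Put $o=0$.

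Take the rules from Lemma 14, and implement a shift by $a$ through the maps $\omega\mapsto\omega+h_j(a,0)$. Since $(h_1,\dots,h_D)$ is injective, induction gives

$$T_X=\{(h_j(w,g))_j\mid w\in X,\ g\in G\}.$$

So the program is expanding and simulates $(M,x,\ell)$. The size bounds follow from $\kappa=O(N^2)$. ∎

### 4.3. Hashing by Automata

For Theorem 1 the number of threads must not grow with $R$. We achieve this by hashing with random automata.

Let $L=2\lambda s$ and $D=\lceil32\lambda/\gamma\rceil$. The string $\theta$ records $\lambda$, $s$ and a table with entries $\theta(j,l,\sigma,b)\in[R^2]$, for $j\in[D]$, $l\in[L]$, $\sigma\in[R^2]$ and $b\in\{0,1\}$. Its length is at most $R^3$ for large $s$.

Let $W$ be the set of binary words of length at most $L$, and let $\diamond$ be the empty word. Put $h_j(\diamond)=(0,1)$. If $h_j(v)=(l-1,\sigma)$, put $h_j(vb)=(l,\theta(j,l,\sigma,b))$, and say that $vb$ *uses* this entry.

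**Lemma 15.** *For fixed $\lambda$ and large $s$, there is a table such that the maps $(v,w,g)\mapsto(h_j(v),h_j(w),g)$, for $j\in[D]$, are $(R,\gamma)$-expanding on $W^2\times G$.*

*Proof.* A *tree* is a prefix-closed subset of $W$ with at most $R$ words of each length. Its *size* is its number of nonempty words. For each $j$ and $l$, count the entries $\theta(j,l,\cdot,\cdot)$ used by the tree and subtract the number of their distinct values. The sum over all $j$ and $l$ is the number of *collisions* of the tree.

Choose the table uniformly at random and fix a tree of size $r\ge1$. Reveal the entries it uses one at a time, level by level. There are at most $Dr$ of them, and each causes a collision with conditional probability at most $R/R^2=2^{-s}$. For large $s$, independently of $r$, the probability of at least $t=\lceil8r/s\rceil$ collisions is at most

$$\binom{Dr}{t}2^{-st}\le(Ds\,2^{-s})^t\le2^{-st/2}\le16^{-r}.$$

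There are at most $4^r$ trees of size $r$, and $\sum_{r\ge1}4^{-r}<1$. So we can fix a table for which every tree of size $r$ has at most $8r/s$ collisions.

Let $S$ be a multiset of at most $R$ words. The *load* of a word is the number of members of $S$ that have it as a prefix. For each $j$ we declare words alive or killed, level by level. The empty word is alive. Group the children of alive words that have positive load by their value under $h_j$. In each group, keep one word of maximal load alive and kill the others. Then $h_j$ is injective on alive words, and the children of alive words use distinct entries.

For $i\ge1$, let $\mathcal T_i$ be the tree of words with load at least $i$. If it contains a killed word, it also contains the surviving word of that group. Hence the number of killed words in $\mathcal T_i$, summed over $j$, is at most the number of collisions of $\mathcal T_i$. The sizes of the trees $\mathcal T_i$ add up to at most $L|S|$. So the total load of killed words, summed over $j$, is at most

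$$8L|S|/s=16\lambda|S|.$$

Every member of $S$ that is not alive has a killed prefix. Thus the same bound holds for the number of members that are not alive, summed over $j$.

Given a set $S'$ of at most $R$ triples, apply this to the multiset of first components and to the multiset of second components. In each thread, triples with both words alive have distinct images. The image sizes therefore add up to at least $(D-32\lambda)|S'|\ge(1-\gamma)D|S'|$. ∎

*Proof of Lemma 7(b).* Let $\Omega_0=(\{0,\dots,L\}\times[R^2])^2$ and $o=((0,1),(0,1))$. Define the *code*

$$\langle v,w,g\rangle=\big((h_j(v),h_j(w),g)\big)_j\in\Omega^D.$$

By Lemma 15, distinct triples have distinct codes. The start tuples are the codes $\langle\diamond,\diamond,g\rangle$. The following operations on codes can be carried out in each thread separately, and they commute with $G$:

- appending a given bit to $v$ or to $w$, where words of length $L$ stay unchanged;
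- replacing $(v,w)$ by $(w,\diamond)$.

Our rules use only compositions of these operations. So $T$ consists of codes, and the program is expanding.

We represent $w\in X$ in the shift program of Lemma 14 by the codes $\langle w,\diamond,g\rangle$. Its start predicate is obtained by appending $L$ zeros. A rule with premises $X_1,X_2$, shift $a$ and conclusion $X_0$ is simulated by $O(L)$ rules with fresh auxiliary predicates.

1. From the start tuples, generate all $\langle w,w+a,g\rangle$. At stage $l$, append a bit $b$ to the first word and $b+a_l$ to the second.
2. From the codes representing $X_1\cap X_2$, generate all $\langle w,w',g\rangle$ with $w\in X_1\cap X_2$ and $|w'|=L$.
3. Intersect these two sets, map $\langle w,w',g\rangle$ to $\langle w',\diamond,g\rangle$, and put the result into $X_0$.

A last rule resets both words of the old goal predicate to $\diamond$ and puts the result into a new predicate Goal. The program simulates $(M,x,\lambda s)$. It has $N^{O(1)}$ rules and $(L+1)^2R^5$ states, so it can be written down in time $(NR)^{O(1)}$. ∎

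## 5. Conclusion

On every template without bounded width, each test between $k$-consistency and level $n^{\delta}$ of sum-of-squares requires time $n^{\Omega(k)}$. Estimating the least rejecting level within $n^{1-\varepsilon}$ is EXPTIME-hard. The same holds for the equivalences between $k$-variable logic and counting logic.

Three questions remain open. First, for fixed $k$ our gap reaches only level $n^\delta$ for a small $\delta$. Reaching $n^{1-\varepsilon}$ by our method would need programs that combine the few states of Lemma 7(a) with the few threads of Lemma 7(b). Second, our bounds concern feasibility. They do not address approximating the optimum of a relaxation of Max-CSP within a constant. Third, tests that solve linear equations over the integers, such as cohomological $k$-consistency, do not lie below sum-of-squares, and our theorems do not cover them.
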